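\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{claim}[proposition]{Claim}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}} \def\DD{{\mathbb D}} \def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}}
\def\cA{\mathcal{A}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Pseudo-arc hedgehogs and the unique ergodicity\\ of Siegel compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a generic rotation number, we construct a non-linearizable holomorphic germ
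whose hedgehogs are all pseudo-arcs, and so contain no arc. It is a limit of
conjugates of rational rotations, with increasingly crooked conjugacies. We also
prove P\'erez-Marco's conjecture that the dynamics on the boundary of a Siegel
compactum is always uniquely ergodic.
\end{abstract}

\section{Introduction}

A holomorphic map $f(z)=e^{2\pi i\alpha}z+O(z^2)$ with $\alpha$ irrational need
not preserve any small disc around the origin. P\'erez-Marco~\cite{PM-acta}
discovered that every neighbourhood of the origin nevertheless contains a
\emph{Siegel compactum}. This is a set $K$ which:
\begin{itemize}
\item[--] is a continuum (compact and connected) containing $0$, and is
  non-degenerate (not a single point),
\item[--] is full: $\CC\setminus K$ is connected,
\item[--] has a neighbourhood on which $f$ is univalent, and satisfies $f(K)=K$.
\end{itemize}
When $f$ is not linearizable, these sets are called \emph{hedgehogs}.

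The name suits the examples whose topology is best understood.
Biswas~\cite{Bis-combs} constructed hedgehogs containing combs of smooth arcs.
For non-linearizable quadratic polynomials with rotation number of high type,
Cheraghi~\cite{Che} proved that the post-critical set is a Cantor bouquet, a
union of arcs issued from the fixed point. Wilder behaviour is known for general
germs. A hedgehog can have positive area, or an inaccessible fixed
point~\cite{Bis-area}. Following the smooth example of Handel~\cite{Han},
Ch\'eritat~\cite{Cht} obtained a Siegel disc bounded by a pseudo-circle; his map
is linearizable, and its small Siegel compacta are analytic discs. As far as we
know, it has remained open whether a hedgehog must have any spine at all: must
it contain an arc? Must it at least be decomposable, that is, the union of two
proper subcontinua? We show that both answers are negative. Recall that the
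\emph{pseudo-arc} is the only non-degenerate arc-like continuum without any
decomposable subcontinuum. Let $\DD$ be the open unit disc.

\begin{theoremA}
There is a dense $G_\delta$ subset $\cA$ of $\RR$, made of irrational numbers,
with the following property. For every $\alpha\in\cA$ there exists a
non-linearizable univalent map $f\colon\DD\to\CC$, with $f(0)=0$ and
$f'(0)=e^{2\pi i\alpha}$, such that every hedgehog of $f$ is a pseudo-arc.

Moreover, the hedgehogs of $f$ are nested and each of them contains a dense orbit.
\end{theoremA}

In the smooth category, the method behind this theorem can also produce several
invariant measures. P\'erez-Marco conjectured that hedgehog dynamics is, on the
contrary, uniquely ergodic. Avila and Cheraghi~\cite{AC} confirmed this for
quadratic polynomials of high type, by near-parabolic renormalization. We prove
it for all maps and all irrational rotation numbers.

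\begin{theoremB}
If $K$ is a Siegel compactum of $f$, then $f\colon\partial K\to\partial K$ has a
unique invariant probability measure. If $0\in\partial K$, in particular if $f$
is not linearizable, it is the Dirac mass at $0$. Otherwise it is the harmonic
measure, seen from $0$, of the component $\Delta$ of the interior of $K$ that
contains $0$, and $f$ is minimal on $\partial\Delta$.
\end{theoremB}

The proof of Theorem~B does not depend on the construction. It is given in
Section~\ref{s.unique}, together with some comments on the two results.
\medskip

\noindent{\it Idea of the construction.} We follow the scheme by which B\'eguin,
Crovisier and J\"ager~\cite{BCJ} decomposed the torus into pseudo-circles, a form
of the Anosov--Katok method~\cite{AK}. The map $f$ is a limit of maps $f_n$
satisfying $H_n\circ f_n=R_{\alpha_n}\circ H_n$, where $R_{\alpha_n}$ is a
rotation of finite order $q_n$ and $H_n$ sends a topological disc $K_n$ onto
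$\overline\DD$. In the chart $H_n$ one draws the next disc $K_{n+1}$. It has the
symmetry of $R_{\alpha_n}$, it is Hausdorff-close to $K_n$, and it is much more
crooked. Because of the symmetry, the new chart can be adopted without changing
$f_n$. Only then is the angle perturbed.

Two points are specific to our setting. First, the symmetry has a fixed point, so
$K_{n+1}$ looks like a star with $q_n$ arms, whereas the limit should look like
an arc. We wind the arms along a tight spiral: a rotation then moves each arm
almost along itself, and a single chain of small sets covers all of them. This
device is adapted from Lewis's construction of periodic homeomorphisms of the
pseudo-arc~\cite{Lew}. Second, the discs $K_n$ shrink to a set with empty
interior, whereas the maps $f_n$ need a common domain. For this reason the $H_n$
are entire functions without critical points, given by Runge's theorem. This is
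Ch\'eritat's version~\cite{Cht} of a technique of P\'erez-Marco~\cite{PM-sym};
see also~\cite{Bis-area}.

\section{A criterion for the existence of pseudo-arc hedgehogs}

\paragraph{2.a -- Crooked maps and crooked sets.}
A continuum is \emph{arc-like} if it admits continuous maps to $\RR$ whose fibres
have uniformly arbitrarily small diameter. It is \emph{hereditarily
indecomposable} if any two of its subcontinua are disjoint or nested.

\begin{theorem*}[Bing~\cite{Bing2}]
Every non-degenerate, arc-like, hereditarily indecomposable continuum is
homeomorphic to the pseudo-arc.
\end{theorem*}

\begin{definition*}
A continuous function $g\colon[0,1]\to\RR$ is \emph{$\eta$-crooked} if, whenever
$a\le b$, one can find $a\le c\le d\le b$ with $|g(c)-g(b)|\le\eta$ and
$|g(d)-g(a)|\le\eta$.
\end{definition*}

For every $\eta>0$ there is an $\eta$-crooked surjection $g\colon[0,1]\to[0,1]$
(see~\cite{Bing1,MT}). Crookedness survives restriction to a subinterval and
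affine reparametrization, in either direction. Hence one may also require that
$g^{-1}(0)=\{0\}$.

The next notion is a finite-scale version of both hypotheses of Bing's theorem.

\begin{definition*}
A compact set $X\subset\CC$ is \emph{crooked at scale $\varepsilon$} if there are
a continuous function $s\colon X\to\RR$ and a number $\eta>0$ such that:
\begin{itemize}
\item[(i)] $|s(z)-s(z')|\le\eta$ implies $|z-z'|\le\varepsilon$;
\item[(ii)] if two continua $A,B\subset X$ intersect, then one of the intervals
  $s(A)$, $s(B)$ lies in the closed $\eta$-neighbourhood of the other.
\end{itemize}
\end{definition*}

This property passes to compact subsets.

\begin{proposition}\label{p.criterion}
If $X$ is crooked at every scale $\varepsilon>0$, then every non-degenerate
continuum contained in $X$ is a pseudo-arc.
\end{proposition}

\begin{proof}
Such a continuum is arc-like by (i). Let $A,B$ be intersecting subcontinua. By
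(i) and (ii), for every $\varepsilon$ one of them lies in the closed
$\varepsilon$-neighbourhood of the other. The same alternative occurs for
arbitrarily small $\varepsilon$, so $A\subset B$ or $B\subset A$.
\end{proof}

\paragraph{2.b -- The objects to be constructed.}
We write $\DD_r=\{|z|<r\}$ and $R_t(z)=e^{2\pi it}z$. At stage $n$ we will have:
\begin{itemize}
\item[--] an entire function $H_n$ without critical points, such that $H_n(0)=0$,
\item[--] a compact set $K_n\subset\overline\DD$ containing $0$, which $H_n$ maps
  homeomorphically onto $\overline\DD$,
\item[--] a rational number $\alpha_n=p_n/q_n$, in lowest terms,
\item[--] a univalent map $f_n\colon\DD_2\to\DD_3$ such that $f_n(0)=0$ and
\begin{equation}\label{e.semiconj}
H_n\circ f_n=R_{\alpha_n}\circ H_n .
\end{equation}
\end{itemize}
We start with $H_0=\id$, $K_0=\overline\DD$, any rational number $\alpha_0$, and
$f_0=R_{\alpha_0}$.

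Let $G_n\colon\overline\DD\to K_n$ be the inverse of $H_n|_{K_n}$. The images
under $G_n$ of the circles $\{|w|=r\}$, $0\le r\le1$, are called the
\emph{leaves} of $K_n$; the outer leaf is $\partial K_n$. By~\eqref{e.semiconj},
the equality $f_n=G_n\circ R_{\alpha_n}\circ H_n$ holds near $0$, hence on all of
$K_n$ by analytic continuation. Thus $f_n$ preserves each leaf,
$f_n^{q_n}=\id$ on $K_n$, and $f_n'(0)=e^{2\pi i\alpha_n}$.

To these data we attach a number $\delta_n>0$, with $\delta_0\le1/4$ and
$\delta_n\le\delta_{n-1}/2$. We take it so small that, for every map
$f\colon\DD_2\to\CC$ with $|f-f_n|\le2\delta_n$, the following iterates are
defined and satisfy
\begin{equation}\label{e.shadow}
|f^j(z)-f_n^j(z)|\le2^{-n}\qquad\text{for } z\in K_n,\ 0\le j\le q_n .
\end{equation}
This is possible because $f_n$ preserves $K_n$ and is uniformly continuous near it.

\paragraph{2.c -- Inductive properties.}
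For every $n\ge0$ we will ensure the following.
\begin{enumerate}
\item\label{a1} The set $K_{n+1}$ is contained in $K_n$, is $2^{-n-3}$-dense in
  $K_n$, and is crooked at scale $2^{-n}$.
\item\label{a2} Every orbit of $f_{n+1}$ in $K_{n+1}$ is $2^{-n-1}$-dense in its
  leaf.
\item\label{a3} One has $|f_{n+1}-f_n|\le\delta_n$ on $\DD_2$.
\end{enumerate}

\begin{remark*}
The function $H_n$ is only required to be injective on $K_n$. Elsewhere
\eqref{e.semiconj} is merely a semi-conjugacy, and $f_n$ need not be periodic.
\end{remark*}

In Section~\ref{s.construction} we define $\cA$ and show that, for every
$\alpha\in\cA$, these properties can be achieved with $\alpha_n\to\alpha$.

\paragraph{2.d -- Proof of Theorem A.}
By property~\ref{a3}, the sequence $(f_n)$ converges uniformly on $\DD_2$ to a
holomorphic map $f$ with $|f-f_n|\le2\delta_n$. One has $f(0)=0$ and
$f'(0)=e^{2\pi i\alpha}$, and $f$ is univalent by Hurwitz's theorem.

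Let $K=\bigcap_n K_n$. This is a continuum containing $0$. It is the Hausdorff
limit of the sets $K_n=f_n(K_n)$, so $f(K)=K$. By property~\ref{a1} it is
$1/4$-dense in $\overline\DD$, hence not contained in $\DD_{1/2}$, and it is
crooked at every scale. By Proposition~\ref{p.criterion}, the set $K$ and all its
non-degenerate subcontinua are pseudo-arcs. In particular $K$ has empty interior.
We will use two facts.
\begin{itemize}
\item[(a)] If $n\ge1$ and $z\in K_n$, every point of the leaf through $z$ is
  within $2^{1-n}$ of $\{f^j(z),\ 0\le j<q_n\}$. This follows from
  property~\ref{a2} and~\eqref{e.shadow}.
\item[(b)] Any given open disc contains a point outside $K$, hence outside $K_n$
  for all large $n$.
\end{itemize}

Let $L\subset\DD_{1/2}$ be a non-degenerate continuum with $0\in L$ and $f(L)=L$.
We claim that $L\subset K$. If not, then for all large $n$ the continuum $L$ is
not contained in $K_n$, so it meets $\partial K_n$. By~(a), the whole leaf
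$\partial K_n$ is within $2^{1-n}$ of $L$. By~(b), any disc centred at a point of
$K$ meets $\partial K_n$ for large $n$. Hence $K\subset L\subset\DD_{1/2}$, a
contradiction.

Therefore every such $L$ is a pseudo-arc. Any two of them are nested, being
intersecting subcontinua of $K$. The map $f$ is not linearizable, since otherwise
one could take for $L$ a closed topological disc.

Let us show that $L$ contains a dense orbit. Let $z_n$ be a point of $L$ at which
$|H_n|$ is maximal, and let $L_n\subset K_n$ be the closed disc bounded by the
leaf through $z_n$. Then $L\subset L_n$. By~(b), any disc centred at a point of
$L$ meets $\partial L_n$ for large $n$. By~(a), the orbit of $z_n$ then visits
any two given non-empty open subsets of $L$, provided $n$ is large. Baire's
theorem gives a point whose orbit is dense in $L$.

The map $z\mapsto2f(z/2)$, restricted to $\DD$, has all the required
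properties.\qed

\section{Inductive construction}\label{s.construction}

We assume that $H_n$, $K_n$, $\alpha_n$, $f_n$ and $\delta_n$ are given. We first
build $H_{n+1}$ and $K_{n+1}$, and then $\alpha_{n+1}$ and $f_{n+1}$.

\paragraph{3.a -- Two preliminary constructions.}
By a \emph{star} we mean a finite union of arcs, its \emph{arms}, which have $0$
as an endpoint and are otherwise disjoint.

\begin{claim}\label{c.star}
For every $q\ge1$ and $\varepsilon>0$, there is a star $T\subset\DD$ which is
invariant under $R_{1/q}$, is $\varepsilon$-dense in $\overline\DD$, and is
crooked at scale $\varepsilon$.
\end{claim}

\begin{proof}
Fix an integer $N\ge\max(2,13/\varepsilon)$ and let $\eta=1/N^2$. Choose an
$\eta/2$-crooked surjection $g\colon[0,1]\to[0,1-1/N]$ with $g^{-1}(0)=\{0\}$.
For $0\le j<q$ and $t\in[0,1]$, set
$$
\gamma_j(t)=g(t)\,\exp\left(2\pi i\Big(Ng(t)+\frac jq+\frac t{4qN}\Big)\right).
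$$
The point $z=\gamma_j(t)$ is $0$ only when $t=0$. Otherwise the number
$\frac1{2\pi}\arg z-N|z|$ modulo $1$ determines $j$ and $t$. Hence the $\gamma_j$
are the arms of a star $T\subset\DD$, and $R_{1/q}$ permutes them.

Define a continuous function $s\colon T\to[0,1]$ and a spiral
$\sigma\colon[0,1]\to\overline\DD$ by
$$
s(\gamma_j(t))=g(t)+\frac jq\,\min\Big(g(t),\frac1N\Big),\qquad
\sigma(r)=r\,e^{2\pi iNr}.
$$
All the arms follow this one spiral, in the sense that
\begin{equation}\label{e.spiral}
|z-\sigma(s(z))|\le3/N\qquad\text{for every } z=\gamma_j(t)\in T.
\end{equation}
Indeed, if $g(t)\le1/N$, then $|z|\le1/N$ and $s(z)\le2/N$. If $g(t)\ge1/N$, then
$Ns(z)=Ng(t)+j/q$. In this case the moduli of $z$ and $\sigma(s(z))$ differ by at
most $1/N$, and their arguments by at most $\pi/(2N)$.

The curve $\sigma([0,1-1/N])$ is $2/N$-dense in every radius of $\overline\DD$,
and $s\circ\gamma_0=g$ takes all values in $[0,1-1/N]$. By~\eqref{e.spiral}, the
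star $T$ is $5/N$-dense in $\overline\DD$. Moreover $\sigma$ is $7N$-Lipschitz, so
$|s(z)-s(z')|\le\eta$ implies $|z-z'|\le6/N+7N\eta\le\varepsilon$. This is
condition~(i).

We turn to condition~(ii). Let $A,B\subset T$ be intersecting continua. Assume
first that they lie in the same arm $\gamma_j$, which we identify with $[0,1]$.
On this arm $s$ is $\eta$-crooked, since it is a $2$-Lipschitz function of $g$.
If (ii) fails, there are $a\in A$ and $b\in B$ with
$$\dist(s(a),s(B))>\eta\quad\text{and}\quad\dist(s(b),s(A))>\eta.$$
By symmetry we may assume $a\le b$. Take $a\le c\le d\le b$ with
$|s(c)-s(b)|\le\eta$ and $|s(d)-s(a)|\le\eta$. Then $c\notin A$ and $d\notin B$.
So $A\subset[0,c)$ and $B\subset(d,1]$, which contradicts
$A\cap B\ne\emptyset$.

In the remaining case one of the two continua, say $A$, contains $0$. Thus
$s(A)=[0,u]$ for some $u$. Write $s(B)=[v,w]$.
\begin{itemize}
\item[--] Suppose $v\le\eta$. If $w\le u$, then $s(B)\subset s(A)$. If $w>u$, then
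  $s(A)$ lies in the closed $\eta$-neighbourhood of $s(B)$.
\item[--] Suppose $v>\eta$. Then $0\notin B$, so $B$ lies in one arm. The
  intersection $A'$ of $A$ with this arm is a continuum which contains $0$ and
  meets $B$. We apply the first case to $A'$ and $B$. Since $0\in s(A')$ is at
  distance more than $\eta$ from $s(B)$, the interval $s(B)$ lies in the closed
  $\eta$-neighbourhood of $s(A')\subset s(A)$.\qedhere
\end{itemize}
\end{proof}

The second claim is the Runge argument of~\cite{Cht}, in the form that we need.

\begin{claim}\label{c.runge}
Let $T$ be a star invariant under $R_{1/q}$, and let $U$ be a neighbourhood of
$T$. There exist a compact set $W$ with $T\subset W\subset U$, and an entire
function $h$ without critical points which fixes $0$, commutes with $R_{1/q}$ and
maps $W$ homeomorphically onto $\overline\DD$.
\end{claim}

\begin{proof}
A star is a full continuum. So an equipotential of $T$ of small potential bounds
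a Jordan domain $\Omega$ with $T\subset\Omega\subset U$ and
$R_{1/q}(\Omega)=\Omega$. Let $\psi\colon\Omega\to\DD_\rho$ be a conformal
isomorphism fixing $0$, where $\rho>1$ is so close to $1$ that
$\psi(T)\subset\DD$. By Schwarz's lemma $\psi$ commutes with $R_{1/q}$. Hence
$\psi'$ is invariant under $R_{1/q}$. So is any holomorphic logarithm of $\psi'$,
as one sees by evaluating at $0$.

By Runge's theorem, $\log\psi'$ is a locally uniform limit on $\Omega$ of
polynomials $P_k$. After averaging over the powers of $R_{1/q}$, we may assume
that they are invariant. The entire functions
$$h_k(z)=\int_0^z e^{P_k(w)}\,dw$$
have no critical point, commute with $R_{1/q}$, and converge to $\psi$ locally
uniformly on $\Omega$. Fix $1<\rho'<\rho$ and let
$\Omega'=\psi^{-1}(\DD_{\rho'})$. The maps $h_k\circ\psi^{-1}$ tend to the
identity in the $C^1$ topology on $\overline\DD_{\rho'}$. So for $k$ large,
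$h=h_k$ is injective on $\Omega'$, and one has $h(\Omega')\supset\overline\DD$ and
$h(T)\subset\DD$. We take $W=(h|_{\Omega'})^{-1}(\overline\DD)$.
\end{proof}

\paragraph{3.b -- Construction of $H_{n+1}$ and $K_{n+1}$.}
Choose $\varepsilon>0$ such that
\begin{equation}\label{e.modulus}
|w-w'|\le3\varepsilon\quad\Longrightarrow\quad|G_n(w)-G_n(w')|\le2^{-n-3}.
\end{equation}
Let $T$ be the star given by Claim~\ref{c.star} for $q_n$ and $\varepsilon$, with
its function $s$ and its constant $\eta$. A finite tree is an absolute retract, so
there is a continuous retraction $\tau\colon\CC\to T$. Let $U\subset\DD$ be a
neighbourhood of $T$ on which $|\tau(z)-z|\le\varepsilon$. Claim~\ref{c.runge}
provides a compact set $W$ and an entire function $h_{n+1}$. We set
$$H_{n+1}=h_{n+1}\circ H_n,\qquad K_{n+1}=G_n(W).$$
Then $H_{n+1}$ is entire, has no critical point, fixes $0$, and maps $K_{n+1}$
homeomorphically onto $\overline\DD$.

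The set $W$ contains $T$, so it is $\varepsilon$-dense in $\overline\DD$. Since
$\tau$ sends intersecting continua to intersecting continua, the function
$s\circ\tau$ and the constant $\eta$ show that $W$ is crooked at scale
$3\varepsilon$. Transporting these two facts by $G_n$ and
using~\eqref{e.modulus}, we get property~\ref{a1}.

\paragraph{3.c -- Choice of $\alpha_{n+1}$ and construction of $f_{n+1}$.}
As $h_{n+1}$ commutes with $R_{\alpha_n}$, equation~\eqref{e.semiconj} gives
$H_{n+1}\circ f_n=R_{\alpha_n}\circ H_{n+1}$. Consider the vector field
$$2\pi i\,\frac{H_{n+1}(z)}{H_{n+1}'(z)}\,\frac{\partial}{\partial z},$$
which is holomorphic on the whole plane. For small real $t$, its flow
$\varphi_{n+1}^t$ is defined and univalent on $\DD_3$. It fixes $0$, satisfies
$H_{n+1}\circ\varphi_{n+1}^t=R_t\circ H_{n+1}$, and tends to the identity
uniformly on $\DD_3$ as $t\to0$. For a rational number $\alpha_{n+1}$ near
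$\alpha_n$, we set
$$f_{n+1}=\varphi_{n+1}^{\,\alpha_{n+1}-\alpha_n}\circ f_n .$$
This map is univalent on $\DD_2$, fixes $0$ and satisfies~\eqref{e.semiconj} at
rank $n+1$. Property~\ref{a3} holds if $|\alpha_{n+1}-\alpha_n|$ is small. It
implies $|f_{n+1}-f_0|\le1/2$, so that $f_{n+1}(\DD_2)\subset\DD_3$.

The map $G_{n+1}$ is uniformly continuous and does not depend on $\alpha_{n+1}$.
Hence property~\ref{a2} holds as soon as $q_{n+1}$ is large, which is automatic
when $\alpha_{n+1}$ is close to $\alpha_n$ and different from it. To sum up, there
is $\lambda_n>0$ such that \emph{every} rational number $\alpha_{n+1}$ with
\begin{equation}\label{e.lambda}
0<|\alpha_{n+1}-\alpha_n|<\lambda_n
\end{equation}
completes the inductive step.

\paragraph{3.d -- Choice of the set $\cA$.}
Only the class of $\alpha$ modulo $1$ matters, so we work in $[0,1]$. Let us fix
the auxiliary choices above once for each finite sequence of angles. Then
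$\lambda_n$ is a function of $(\alpha_0,\dots,\alpha_n)$. Call a sequence of
rational numbers of $[0,1]$ \emph{admissible} if its denominators are strictly
increasing and \eqref{e.lambda} holds at each step.

A rational number $r\in[0,1]$ of denominator $q$ is the last term of finitely many
admissible sequences, among which is the sequence $(r)$. Let $\lambda(r)>0$ be the
minimum of $1/q$ and of the corresponding numbers $\lambda_n$. We define $\cA$,
modulo $1$, as the set of irrational $\alpha\in(0,1)$ such that
$$|\alpha-r|<\lambda(r)/2\quad\text{for infinitely many rational numbers } r\in[0,1].$$
This is a dense $G_\delta$ set. Given $\alpha\in\cA$, choose among these numbers
$r$ a sequence $(\alpha_n)$ with strictly increasing denominators and with
$|\alpha-\alpha_n|$ decreasing. It converges to $\alpha$, and
$0<|\alpha_{n+1}-\alpha_n|<\lambda(\alpha_n)$. By induction it is admissible.
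This completes the construction.

\section{Unique ergodicity, minimality and further remarks}\label{s.unique}

In our example, $K$ is surrounded by the curves $\partial K_n$, along which $f$
behaves for a long time like a rotation. Such curves exist around any Siegel
compactum: they are the quasi-invariant curves of
P\'erez-Marco~\cite{PM-DF,PM-qi}, who combined them with the maximum principle to
show that some iterates of $f$ tend to the identity on the compactum. We apply the
maximum principle instead to the Birkhoff averages of \emph{harmonic
polynomials}, that is, real parts of complex polynomials. These functions suffice
because of the following classical result.

\begin{theorem*}[Walsh--Lebesgue, see {\cite[Chapter II]{Gam}}]
If $K\subset\CC$ is compact and full, every continuous real function on
$\partial K$ is a uniform limit of harmonic polynomials.
\end{theorem*}

From now on $K$ is an arbitrary Siegel compactum of a map
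$f(z)=e^{2\pi i\alpha}z+O(z^2)$, with $\alpha$ irrational.

\begin{proposition}\label{p.averages}
There is a sequence of integers $Q\to\infty$ along which, for every harmonic
polynomial $u$, the averages $u_Q=\frac1Q\sum_{j=0}^{Q-1}u\circ f^j$ converge to
$u(0)$ uniformly on $K$.
\end{proposition}

\begin{proof}
Let $\psi\colon\CC\setminus\overline\DD\to\CC\setminus K$ be a conformal
isomorphism fixing infinity. By~\cite{PM-acta}, the map
$\psi^{-1}\circ f\circ\psi$ extends holomorphically across the unit circle, and
induces on it an analytic diffeomorphism with rotation number $\alpha$. Set
$E(\zeta)=\psi(e^{-2\pi i\zeta})$ for $\im\zeta>0$, and let $F$ be a lift of this
diffeomorphism to the coordinate $\zeta$. Its rotation number $\rho$ is
irrational. We fix $b>0$ and $M\ge1$ such that:
\begin{itemize}
\item[--] on the strip $|\im\zeta|\le b$, the maps $F$ and $\log DF$ are
  holomorphic and $\log DF$ is $M$-Lipschitz,
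\item[--] for $0<\im\zeta\le b$, the point $E(\zeta)$ is in the domain of $f$ and
  $f(E(\zeta))=E(F(\zeta))$.
\end{itemize}
We also fix $c>0$ with $2ce^M\le\min(b,1/(4M))$, and we let $C=2e^M/c$.
\smallskip

\noindent\emph{Real estimates.} These belong to Denjoy's theory, see
\cite[Chapter I]{dMvS}. Let $p/q$ and $P/Q$ be consecutive convergents of $\rho$,
with $q<Q$ large. For $x\in\RR$, let $I(x)$ be the interval bounded by $x$ and
$S(x)=F^q(x)-p$, and let $m(x)>0$ be its length. By Denjoy's theorem $F$ is
topologically conjugate to the translation by $\rho$, so $\max m\to0$ as
$Q\to\infty$. The intervals $F^j(I(x))=I(F^jx)$, $0\le j<Q$, have disjoint
interiors modulo $1$. Consequently
\begin{equation}\label{e.real}
\sum_{j=0}^{Q-1}m(F^jx)\le1
\qquad\text{and}\qquad
e^{-M}\le\frac{m(x)\,DF^j(x)}{m(F^jx)}\le e^M\quad(0\le j<Q).
\end{equation}
If $x'\in I(x)$, then $I(x')\subset I(x)\cup S(I(x))$ and
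$I(x)\subset I(x')\cup S^{-1}(I(x'))$. Denjoy's inequality $|\log DS|\le M$
therefore gives
\begin{equation}\label{e.comparable}
\frac1{2e^M}\le\frac{m(x')}{m(x)}\le2e^M\qquad\text{for } x'\in I(x).
\end{equation}

\noindent\emph{Complex estimates.} The following is an elementary form of a lemma
of Yoccoz~\cite{Yoc}. For $0\le j<Q$, the map $F^j$ is defined on the disc
$|\zeta-x|\le c\,m(x)$, sends it into the strip, and satisfies on it
\begin{equation}\label{e.complex}
\left|\frac{DF^j(\zeta)}{DF^j(x)}-1\right|\le\frac12 .
\end{equation}
Indeed, assume that \eqref{e.complex} holds for all indices $k\le j$.
By~\eqref{e.real},
$$|F^k\zeta-F^kx|\le2c\,m(x)\,DF^k(x)\le2ce^M\,m(F^kx)\le b .$$
Hence $F^{j+1}$ is defined on the disc. Summing over $k$, we get
$|\log DF^{j+1}(\zeta)-\log DF^{j+1}(x)|\le2ce^MM\le1/4$, which
implies~\eqref{e.complex} for $j+1$.

Integrating~\eqref{e.complex} along vertical segments, we obtain
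\begin{equation}\label{e.vertical}
F^j(x+iy)=F^jx+iy\,DF^j(x)(1+\theta),\quad|\theta|\le\tfrac12,
\end{equation}
for $0<y\le c\,m(x)$ and $0\le j<Q$. Consider the curve and the rectangles
\begin{align*}
\Gamma(x)&=x+ic\,m(x),\\
B(x)&=\{\zeta:\ |\re\zeta-x|\le Cm(x),\ \ m(x)/C\le\im\zeta\le Cm(x)\}.
\end{align*}
From \eqref{e.real}, \eqref{e.comparable} and~\eqref{e.vertical}, we get
\begin{equation}\label{e.boxes}
\Gamma(I(x))\subset B(x)\qquad\text{and}\qquad
F^j(\Gamma(x))\in B(F^jx)\quad(0\le j<Q).
\end{equation}

The images of these rectangles under $E$ are small. Indeed, if $\im\zeta<1/2$,
then $E$ is univalent on the disc of centre $\zeta$ and radius $\im\zeta$, and it
omits $K$. Koebe's theorem gives $|E'(\zeta)|\im\zeta\le4\dist(E(\zeta),K)$. So
for large $Q$ the diameter of $E(B(x))$ is at most
$$12\,C^2\,\sup\{\dist(E(\zeta),K):\ 0<\im\zeta\le C\max m\},$$
which tends to $0$ as $Q\to\infty$. Thus, given $u$ and $\varepsilon>0$, for all
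large $Q$ the oscillation of $u\circ E$ on every rectangle $B(x)$ is at most
$\varepsilon$.
\smallskip

\noindent\emph{Averages on the curve.} The function $v=u\circ E\circ\Gamma$ is
continuous and $1$-periodic. By~\eqref{e.boxes}, its oscillation on every interval
$I(x)$ is at most $\varepsilon$, and
\begin{equation}\label{e.compare}
\Big|u_Q\big(E(\Gamma(x))\big)-\frac1Q\sum_{j=0}^{Q-1}v(F^jx)\Big|\le\varepsilon .
\end{equation}
Let $\tilde v$ be the function $v$ read in a coordinate $\xi$ in which $F$ is the
translation by $\rho$. In this coordinate the intervals $I(x)$ have length
$|q\rho-p|>1/(2Q)$. So $\tilde v$ varies by at most $2\varepsilon$ on any interval
of length $1/Q$. For $0\le j<Q$, the point $\xi+j\rho$ is within $1/Q$ of
$\xi+jP/Q$, and the latter points divide the circle into $Q$ equal arcs. Hence
$\frac1Q\sum_j\tilde v(\xi+j\rho)$ is within $4\varepsilon$ of the constant
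$\kappa=\int_0^1\tilde v$. With~\eqref{e.compare}, we find that
$|u_Q-\kappa|\le5\varepsilon$ on $E(\Gamma(\RR))$.
\smallskip

\noindent\emph{Maximum principle.} The set
$$X=K\cup E\big(\{x+iy:\ 0<y\le c\,m(x)\}\big)$$
is compact, with boundary $E(\Gamma(\RR))$. The set $K$ is invariant, and the
points in~\eqref{e.vertical} satisfy $0<\im\zeta\le b$. So the iterates $f^j$,
$0\le j<Q$, are defined and holomorphic near $X$, and $u_Q$ is harmonic there.
Therefore $|u_Q-\kappa|\le5\varepsilon$ on $X$. Since $u_Q(0)=u(0)$, we conclude
that $|u_Q-u(0)|\le10\varepsilon$ on $K$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The compact set $\partial K$ is invariant, so it carries an invariant probability
measure $\nu$. For every harmonic polynomial $u$ one has
$\int u\,d\nu=\int u_Q\,d\nu$, and Proposition~\ref{p.averages} gives
$$\int u\,d\nu=u(0).$$
By the Walsh--Lebesgue theorem, at most one probability measure on $\partial K$
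satisfies these identities. This proves uniqueness. If $0\in\partial K$, the Dirac
mass at $0$ satisfies them, so it equals $\nu$.

Otherwise $0$ belongs to a component $\Delta$ of the interior of $K$. This
component is bounded and invariant, and it is simply connected because $K$ is
full. So $f$ is linearizable, by Schwarz's lemma. The harmonic measure of $\Delta$
at $0$ is carried by $\partial\Delta\subset\partial K$ and satisfies the same
identities, so it equals $\nu$. Its support is all of $\partial\Delta$, since
every boundary point of $\Delta$ is regular for the Dirichlet problem. Any
non-empty compact invariant subset of $\partial\Delta$ carries an invariant
probability measure, which must be $\nu$. Hence it is equal to $\partial\Delta$.
\end{proof}
\medskip

Let us return to the maps of Theorem~A. The pseudo-arc is
homogeneous~\cite{Bing1}. So the topology of their hedgehogs does not single out
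the fixed point, in contrast with a Cantor bouquet. The dynamics does: there are
dense orbits, but by Theorem~B every orbit in a hedgehog spends asymptotically all
its time near $0$. In particular, the pseudo-arc carries a transitive, uniquely
ergodic homeomorphism of zero entropy which is the restriction of a holomorphic
map.
\medskip

We end with the limits of the two arguments. Runge's theorem gives us no estimate
on $\lambda_n$, so we have no explicit arithmetic description of $\cA$. We do not
know whether Theorem~A holds for every non-Brjuno number, that is, whenever
non-linearizable germs exist. The construction produces maps on a disc, and says
nothing about polynomials or entire functions. Finally, the proof of Theorem~B
uses that $f$ is univalent near $K$, so it does not apply to a Siegel disc with a
critical point on its boundary.

\end{document}
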